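\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\Q{\mathbb Q}
\def\T{\mathbb T}
\def\E{\mathcal E}
\def\W{\mathcal W}
\def\fn{\mathfrak n}
\def\fk{\mathfrak k}
\def\fh{\mathfrak h}
\def\fu{\mathfrak u}
\def\fz{\mathfrak z}
\def\e{\epsilon}
\def\la{\lambda}
\def\Id{\mathrm{Id}}
\def\Ad{\mathrm{Ad}}
\def\tr{\operatorname{tr}}
\def\dist{\operatorname{dist}}
\def\CH{C^{1+\text{H\"older}}}

\begin{document}

\title[Periodic data rigidity for nilmanifold automorphisms]
{Periodic data rigidity\\ for nilmanifold automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
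We study Anosov diffeomorphisms that are topologically conjugate to a hyperbolic automorphism $L$ of a nilmanifold. If $L$ is irreducible with sorted spectrum and all periodic orbits of the diffeomorphism have the same Lyapunov exponents, we show that the conjugacy is $\CH$. The result is global, the exponents may have any multiplicities, and both conditions on $L$ are necessary. We also prove that a hyperbolic toral automorphism is periodic data rigid if and only if one of its powers has irreducible minimal polynomial.
\end{abstract}

\maketitle

\section{Introduction and statements of the results}

This paper deals with Anosov diffeomorphisms that are topologically conjugate to an automorphism of a nilmanifold. The problem is to decide for which automorphisms the derivatives at periodic points detect whether the conjugacy is smooth.

A {\it nilmanifold} is a quotient $M=N/\Gamma$ of a simply connected nilpotent Lie group by a lattice. An automorphism $L$ of $N$ with $L\Gamma=\Gamma$ acts on $M$ and on the Lie algebra $\fn$. It is {\it hyperbolic} if it has no eigenvalues of modulus one. Throughout, $f$ is a $\CH$ Anosov diffeomorphism of a compact manifold $X$, and $h:X\to M$ is a homeomorphism such that
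$$
h\circ f=L\circ h .
$$
Such $L$ and $h$ exist whenever $X$ is a nilmanifold \cite{F,M}. The map $h$ is bi-H\"older \cite[19.1.2]{KtH}, and it is unique up to an affine map of $M$ \cite{W}.

If $h$ is a $C^1$ diffeomorphism, then $f$ {\it has the periodic data of $L$}: the linear maps $D_pf^n$ and $L^n$ are conjugate whenever $f^np=p$. In particular, $f$ has {\it constant periodic exponents}: all its periodic orbits have the same Lyapunov exponents, counted with multiplicity. The automorphism $L$ is {\it periodic data rigid} if $h$ is a $\CH$ diffeomorphism for every $f$ with the periodic data of $L$.

Rigidity in dimension two is due to de la Llave, Marco and Moriy\'on, see \cite{L92}. Reducible counterexamples on higher dimensional tori were found in \cite{L92,L02,G08}. For irreducible toral automorphisms, rigidity was proved under restrictions on the spectrum in \cite{GG,G08,GKS,DG}, and recently in full generality by Wang \cite{Wa}. Kalinin and Sadovskaya \cite{KS26} obtained it for some reducible ones: the diagonalizable automorphisms whose Lyapunov foliations have dense leaves and dimension at most two.

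On other nilmanifolds, the known results require {\it simple Lyapunov spectrum}, that is, eigenvalues of distinct moduli. To state them, let $\fn_1=\fn$ and $\fn_{j+1}=[\fn,\fn_j]$, and let $L_j$ be the map induced on a nonzero quotient $\fn_j/\fn_{j+1}$. Following DeWitt \cite{D}, we say that
\begin{itemize}
\item $L$ is {\it irreducible} if the characteristic polynomial of each $L_j$ is irreducible over $\Q$;
\item $L$ has {\it sorted spectrum} if $\big|\log|\la|\big|>\big|\log|\mu|\big|$ whenever $i<j$, $\mu$ is an eigenvalue of $L_i$, $\la$ is an eigenvalue of $L_j$, and they lie on the same side of the unit circle.
\end{itemize}
For simple Lyapunov spectrum, DeWitt showed that these two conditions characterize local rigidity, and DeWitt and Gogolev \cite{DG} made the result global. The case of multiple exponents remained open. As Wang points out in \cite{Wa}, the toral proofs start from intermediate invariant foliations, which need not exist in this case. Our main result settles it.

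\begin{theorem}\label{main}
Let $L$ be an irreducible hyperbolic automorphism of a nilmanifold with sorted spectrum. Let $f$ be a $\CH$ Anosov diffeomorphism conjugate to $L$ by a homeomorphism $h$. If $f$ has constant periodic exponents, then $h$ is a $\CH$ diffeomorphism. In particular, $L$ is periodic data rigid.
\end{theorem}

The exponents of $f$ are not assumed to be those of $L$, and its return maps may a priori have Jordan blocks. The local theorem in \cite{D} also applies when only the volume exponents are known, and we do not consider that setting.

For an example, take the Heisenberg algebra over $\Q(\sqrt3)$ with basis $e_1$, $e_2$, $e_3=[e_1,e_2]$. Viewed over $\Q$, it defines a six-dimensional group $N$ with the lattice $\exp(\mathcal Oe_1+\mathcal Oe_2+\frac12\mathcal Oe_3)$, where $\mathcal O=\Z[\sqrt3]$. Put $\omega=2+\sqrt3$ and
$$
Le_1=e_2,\qquad Le_2=-\omega e_1,\qquad Le_3=\omega e_3 .
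$$
The characteristic polynomials of $L_1$ and $L_2$ are $t^4+4t^2+1$ and $t^2-4t+1$, so Theorem \ref{main} applies. The slow unstable distribution is a contact structure on the unstable leaves, and no foliation is tangent to it.

The conditions on $L$ in Theorem \ref{main} cannot be weakened.

\begin{theorem}\label{converse}
Let $L$ be a hyperbolic automorphism of a nilmanifold which is not irreducible or does not have sorted spectrum. Then there are volume preserving $C^\infty$ diffeomorphisms $f$, arbitrarily $C^\infty$ close to $L$ and not $C^1$ conjugate to it, such that $D_pf^n$ and $L^n$ have the same characteristic polynomial whenever $f^np=p$.
\end{theorem}

These two theorems determine all nilmanifold automorphisms for which periodic exponents detect smoothness. Matrices with the same simple eigenvalues are conjugate, so we also obtain the following.

\begin{corollary}
Suppose that no power of $L$ has a repeated eigenvalue. Then $L$ is periodic data rigid if and only if it is irreducible with sorted spectrum.
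\end{corollary}

With repeated eigenvalues, conjugacy of the return maps says more than equality of the exponents, and some reducible automorphisms become rigid. On tori we find all of them.

\begin{theorem}\label{tori}
For a hyperbolic automorphism $L$ of $\T^d$ the following are equivalent.
\begin{itemize}
\item[{\bf (1)}] $L$ is periodic data rigid.
\item[{\bf (2)}] Every $C^\infty$ diffeomorphism that is sufficiently $C^\infty$ close to $L$ and has the periodic data of $L$ is $C^1$ conjugate to $L$.
\item[{\bf (3)}] The minimal polynomial of some power $L^q$, $q\in\N$, is irreducible over $\Q$.
\end{itemize}
In this case $h$ is $C^\infty$ for every $C^\infty$ diffeomorphism $f$ of $\T^d$ as in {\rm (1)}.
\end{theorem}

For instance, $L_0\times L_0$ is rigid for every irreducible $L_0$. If $L_0$ has a non-real eigenvalue, this is not covered by \cite{Wa} or \cite{KS26}. Our results leave periodic data rigidity undecided only for those non-toral automorphisms in Theorem \ref{converse} that have a power with a repeated eigenvalue.

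\vskip.1cm
Section 2 collects facts on nilmanifolds, invariant splittings and holonomies. Theorem \ref{main} is proved in Section 3, and Theorems \ref{converse} and \ref{tori} in Section 4.

Both rigidity proofs have the same outline. We map each fast unstable leaf of $f$ onto its slowest Lyapunov direction, by a version of the non-stationary linearization of \cite{S05}, and read this map in the group coordinates given by $h$. The conjugacy is smooth once these maps are homomorphisms. To prove that they are, we adapt the recurrence argument of Sadovskaya \cite{S26}, which appears for linear cocycles in \cite{KS26}. In that argument the powers of a cocycle at a fixed point return close to the identity, and closing homoclinic orbits at the return times converts periodic data into information on holonomies. We apply it to traces of products of homoclinic loops. We then use return times again, as renormalization scales, to force equality in a triangle inequality in $L^2$. This step and a commutator argument replace the missing foliations.

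Several other ingredients have predecessors. The semigroup of homoclinic loops comes from \cite{Pa}, and its traces were used in \cite{CL}. Proposition \ref{flag}(a) is a form of \cite[Theorem 3.9]{KS13}. For irreducible toral automorphisms, Proposition \ref{flag}(b) and differentiation of $h$ along curves appear in \cite{Wa}. The use of dense slow leaves to control fast ones goes back to \cite{GG,G08}. Our counterexamples are shears of the kind used in \cite{L92,L02,G08,D}.

\section{Preliminaries}

\subsection{Nilmanifold automorphisms}
The group $N$ acts on $M$ on the left and preserves the Haar measure. We identify $T_xM$ with $\fn$ by $v\mapsto\frac d{dt}\big|_{t=0}\exp(tv)x$, and write $o=e\Gamma$ and $x_n=L^nx$. The periodic points of $L$ and the homoclinic points of $o$ are dense in $M$.

A subspace of $\fn$ is {\it rational} if it is spanned by rational combinations of vectors in $\log\Gamma$. The eigenvalues of $L$ are algebraic units. Hence $L$ has both expanding and contracting eigenvalues on each nonzero rational invariant subquotient of $\fn$.

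Let $E_\rho$ be the sum of the generalized eigenspaces for the eigenvalues of modulus $\rho$. Then $[E_\rho,E_{\rho'}]\subset E_{\rho\rho'}$. Let $U_{\ge\rho}$ and $U_{>\rho}$ be the connected groups with Lie algebras $\bigoplus_{\rho'\ge\rho}E_{\rho'}$ and $\bigoplus_{\rho'>\rho}E_{\rho'}$. The group $N^u=U_{>1}$ acts freely on $M$, and its orbits are the unstable leaves. When $L$ is diagonalizable over $\C$, we use an inner product for which the spaces $E_\rho$ are orthogonal and $\rho^{-1}L$ is an isometry of $E_\rho$. Subgroups of $N$ carry the corresponding right-invariant metrics.

\begin{lemma}\label{sorted}
$L$ is irreducible with sorted spectrum if and only if both $L$ and $L^{-1}$ have the following property.
\begin{itemize}
\item[{\bf (S)}] For every invariant rational ideal $\fk$, each expanding eigenvalue on $\fk$ has larger modulus than each expanding eigenvalue on $\fn/\fk$.
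\end{itemize}
In this case the eigenvalues of $L$ are simple.
\end{lemma}

\begin{proof}
Property (S) for $L^{\pm1}$ and the ideals $\fn_j$ says that the spectrum is sorted. Suppose that $L_j$ is reducible. Take the irreducible factor of its characteristic polynomial that has an expanding root of least modulus. It is the characteristic polynomial of a proper rational invariant subspace of $\fn_j/\fn_{j+1}$. The preimage of this subspace is an ideal violating (S).

Conversely, let $L$ be irreducible with sorted spectrum, let $\fk\ne0$ be an invariant rational ideal, and let $j$ be maximal with $\fk\subset\fn_j$. Irreducibility gives $\fk+\fn_{j+1}=\fn_j$. Taking brackets with $\fn$, we get $\fn_i\subset\fk+\fn_{i+1}$ for all $i\ge j$. So $\fk=\fn_j$, and (S) holds. Finally, each $L_j$ has simple eigenvalues, and different $L_j$ have none in common.
\end{proof}

\begin{lemma}\label{invariant}
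Suppose that $L$ satisfies {\rm (S)}. Let $\rho>1$ and let $F\ne0$ be an invariant subspace of $E_\rho$. A continuous function on $M$ that is invariant under $\exp v$ for all $v\in F$ is invariant under $U_{\ge\rho}$.
\end{lemma}

\begin{proof}
Let $v\in F$, and let $\fk(v)$ be the smallest rational subspace containing $\Ad_Nv$. It is invariant under $\Ad_\Gamma$, so it is an ideal. For $g\in N$, let $\fh_g$ be the smallest rational subalgebra containing $\Ad_g^{-1}v$. A nilflow is minimal if its projection to the maximal torus factor is minimal \cite{AGH}. Hence the closure of $\exp(\R v)g\Gamma$ is $g\exp(\fh_g)\Gamma$.

There are countably many rational subalgebras $\fh$. For each of them the algebraic set $\{g:\Ad_g^{-1}v\in\fh\}$ is either nowhere dense or all of $N$. So $\fh_g\supset\fk(v)$ for a dense set of $g$. By continuity, the function is invariant under the normal subgroup $\exp\fk(v)$. It is therefore invariant under $\exp\fk$, where $\fk=\sum_{v\in F}\fk(v)$. This is an invariant rational ideal with an eigenvalue of modulus $\rho$. By (S), it contains the Lie algebra of $U_{\ge\rho}$.
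\end{proof}

\subsection{Invariant splitting and fast foliations}
By \cite{DG}, a H\"older linear cocycle with constant periodic exponents over a transitive Anosov diffeomorphism has a dominated splitting at every gap between the exponents. Suppose that $f$ has constant periodic exponents. Combining this result with \cite[Theorem 1.3]{K11}, as in \cite[Sections 3.1--3.2]{KS26}, we get a H\"older $Df$-invariant splitting of $TX$. It has one summand $\E$ for each exponent $\chi$, and
\begin{equation}\label{rates}
\|Df^n|_{\E}\|\le C_\e\, e^{n\chi+\e|n|}\quad\text{for all }n\in\Z\text{ and }\e>0.
\end{equation}

Let $\chi_1<\dots<\chi_l$ be the positive exponents, with summands $\E_1,\dots,\E_l$. The bundle $\E_i\oplus\dots\oplus\E_l$ is tangent to a strong unstable foliation $\W_i$ with uniformly $C^1$ leaves \cite{HPS}. The leaves are characterized by their rate of contraction under $f^{-1}$. Hence every $C^1$ curve tangent to this bundle lies in a leaf. We let $\W_{l+1}$ be the foliation by points.

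\subsection{Holonomies}
Let $A$ be a H\"older linear cocycle over $L$, on a H\"older sub-bundle $V$ of $M\times\R^\nu$, such that
\begin{equation}\label{one}
\|A^n_x\|\le C_\e\,\rho^ne^{\e|n|}\quad\text{for all }x\in M,\ n\in\Z\text{ and }\e>0 .
\end{equation}
We identify nearby fibers in a H\"older way. By \cite[Proposition 4.2]{KS13}, the {\it holonomies}
$$
H^s_{x,y}=\lim_{n\to+\infty}(A^n_y)^{-1}A^n_x\quad\text{and}\quad
H^u_{x,y}=\lim_{n\to-\infty}(A^n_y)^{-1}A^n_x
$$
exist for $y\in W^s(x)$ and $y\in W^u(x)$, respectively. They do not depend on the identifications, and the convergence is uniform at bounded leaf distance. Each of the two families satisfies
\begin{itemize}
\item[{\bf (H1)}] $H_{y,z}H_{x,y}=H_{x,z}$ and $H_{x,x}=\Id$;
\item[{\bf (H2)}] $A_yH_{x,y}=H_{Lx,Ly}A_x$;
\item[{\bf (H3)}] $\|H_{x,y}-\Id\|\le C\dist(x,y)^\alpha$ on local leaves, for some $\alpha>0$.
\end{itemize}
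Holonomies preserve H\"older invariant sub-bundles and induce the holonomies of the quotients. They are isometries if the maps $\rho^{-1}A_x$ are.

\begin{lemma}\label{intertwine}
Let $L$ be diagonalizable and let $F\subset E_\rho$ be invariant. Let $q_x:F\to V_x$ be jointly continuous maps with $q_{Lx}(\rho^{-1}Lv)=\rho^{-1}A_xq_x(v)$. Suppose that the maps $\rho^{-1}A_x$ are isometries, or that all $q_x$ are linear and onto. Then $q_y=H_{x,y}\,q_x$ along stable and unstable leaves.

If the maps $q_x$ are linear, then they depend H\"older continuously on $x$ and have a common $L$-invariant kernel.
\end{lemma}

\begin{proof}
In both cases the maps $\rho^{-n}A^n_x$, $n\in\Z$, are uniformly bounded. In the second case this follows from $A^n_xq_x=q_{x_n}L^n$ and compactness. For $v^n=\rho^{-n}L^nv$, property (H2) gives
$$
q_y(v)-H_{x,y}q_x(v)=\rho^{n}A^{-n}_{y_n}\big(q_{y_n}(v^n)-H_{x_n,y_n}q_{x_n}(v^n)\big).
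$$
Since $|v^n|=|v|$, the right side tends to zero as $n\to+\infty$ or $n\to-\infty$, by (H3) and uniform continuity. The last statement follows from (H3) and the local product structure.
\end{proof}

The lemma holds for complex bundles, with $F\subset E_\rho\otimes\C$, by the same proof.

\section{Proof of Theorem \ref{main}}

\subsection{Reduction to linearity of the developing maps}\label{reduction}
In this subsection we assume only that $L$ is diagonalizable and that $f$ has constant periodic exponents. We write $\bar x=h^{-1}(x)$. For a nontrivial connected invariant subgroup $G\subset N^u$, let $\rho(G)$ be the least modulus of an eigenvalue of $L$ on its Lie algebra.

\begin{lemma}\label{compare}
{\bf (a)} If $h$ maps a $C^1$ curve with distinct endpoints, tangent to $\E_i$, into a $G$-orbit, then $e^{\chi_i}\ge\rho(G)$.

{\bf (b)} If $h$ maps the leaves of $\W_i$ onto the $G$-orbits, then $h$ and $h^{-1}$ are uniformly continuous in the leaf metrics, and $e^{\chi_i}=\rho(G)$.
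\end{lemma}

\begin{proof}
The $h$-images of two points that are close in an unstable leaf differ by a small element of $N^u$. The action is free, so this element belongs to $G$ if the images are in one $G$-orbit.

(a) Let the images of the endpoints differ by $g\in G$. The $n$th iterate of the curve has length $O(e^{n(\chi_i+\e)})$. Cutting it into short pieces, we see that $\dist_G(L^ng,e)=O(e^{n(\chi_i+\e)})$. On the other hand, this distance is at least $\rho(G)^n\dist_G(g,e)$.

(b) Uniform continuity of $h$ was shown above. By invariance of domain, $h$ maps each leaf homeomorphically onto an orbit. The leaf sphere of a small radius $\delta$ about $\bar x$ is at distance at least $\delta/2$ from $\bar x$ in $X$. So its image misses the $\delta'$-ball about $x$ in $Gx$, where $\delta'$ does not depend on $x$. This ball is connected, hence it lies in the image of the $\delta$-ball. Thus $h^{-1}$ is uniformly continuous.

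Take $v\ne0$ in $E_{\rho(G)}$ tangent to $G$, and put $y=\exp(v)x$. The points $x_n$ and $y_n$ are joined in their orbit by a curve of length $O(\rho(G)^n)$. Hence the leaf distance between $f^n\bar x$ and $f^n\bar y$ is $O(\rho(G)^n)$. By \eqref{rates}, $e^{\chi_i}\le\rho(G)$. The opposite inequality follows from (a), since curves tangent to $\E_i$ exist by Peano's theorem.
\end{proof}

We will prove by induction on $i$ that, for some modulus $\rho>1$ of an eigenvalue,
\begin{equation}\label{induction}
h\text{ maps the leaves of }\W_i\text{ onto the orbits of }U=U_{\ge\rho}.
\end{equation}
This is true for $i=1$. Assume it for some $i$, so that $\rho=e^{\chi_i}$. Put $E=E_\rho$ and $U'=U_{>\rho}$, and let $\fu$ and $\fu'$ be the Lie algebras of $U$ and $U'$. Note that $[U,U]\subset U'$. Let
$$
V_x=\E_i(\bar x)\quad\text{and}\quad A_x=D_{\bar x}f|_{V_x}.
$$
This is a H\"older cocycle over $L$ satisfying \eqref{one}. Holonomies without a superscript are the unstable ones.

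Embed $X$ in $\R^\nu$. Let $\pi_x:\R^\nu\to V_x$ be the projection along the other summands and the normal space. For $\bar y\in\W_i(\bar x)$ we define the {\it developing map}
$$
\Pi_x(\bar y)=\lim_{n\to\infty}A^n_{x_{-n}}\pi_{x_{-n}}(f^{-n}\bar y-f^{-n}\bar x).
$$
To see that the limit exists, we differentiate the $n$th term along the leaf. The derivative is
$$
A^n_{x_{-n}}\pi_{x_{-n}}A^{-n}_y\pi_y+A^n_{x_{-n}}\pi_{x_{-n}}(\pi_{x_{-n}}-\pi_{y_{-n}})\,Df^{-n}|_{T_{\bar y}\W_i}.
$$
The first summand tends to $H_{y,x}\pi_y$. The second is $O(e^{2\e n}\dist(x_{-n},y_{-n})^\alpha)$ and tends to zero. Both limits are uniform at bounded leaf distance, and all terms vanish at $\bar y=\bar x$. So $\Pi_x$ exists, is $C^1$, and
\begin{equation}\label{derivative}
D_{\bar y}\Pi_x=H_{y,x}\,\pi_y|_{T_{\bar y}\W_i}.
\end{equation}
Thus $\Pi_x$ is a submersion, and the components of its level sets are leaves of $\W_{i+1}$.

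Put $P_x(u)=\Pi_x(\overline{ux})$ for $u\in U$. By Lemma \ref{compare}(b), $P_x(u)$ is jointly continuous and each $P_x:U\to V_x$ is an open map. We regard $P(u)$ as a section of $V$, and let $U$ act on sections by
$$
(T_us)(x)=H_{ux,x}\,s(ux).
$$
By \eqref{derivative}, (H1) and (H2), the family $Q=P$ satisfies
\begin{equation}\label{family}
Q(wu)=Q(u)+T_uQ(w)\quad\text{and}\quad Q_{Lx}(Lu)=A_x\,Q_x(u).
\end{equation}
More generally, let $G\subset U$ be a connected invariant subgroup and let $W$ be a H\"older invariant subquotient of $V$ or of $V\otimes\C$. A {\it developing family} on $G$ is a jointly continuous family $Q_x:G\to W_x$ satisfying \eqref{family}. If all $Q_x$ are homomorphisms, then $Q_x(\exp v)$ is linear in $v$ and
\begin{equation}\label{vanish}
Q=0\quad\text{on }G\cap U' .
\end{equation}
Indeed, $Q_x(\exp v)=A^n_{x_{-n}}Q_{x_{-n}}(\exp L^{-n}v)$, which tends to zero for $v\in\fu'$.

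\begin{proposition}\label{reduce}
Suppose that all $P_x$ are homomorphisms whenever \eqref{induction} holds, and that the same is true for $f^{-1}$ and $L^{-1}$. Then $h$ is a $\CH$ diffeomorphism.
\end{proposition}

\begin{proof}
Assume \eqref{induction}. By \eqref{vanish}, $P_x(\exp(v+v'))=C_xv$ for $v\in E$ and $v'\in\fu'$, where $C_x:E\to V_x$ is linear. It is onto because $P_x$ is open. By Lemma \ref{intertwine}, $C_x$ is H\"older in $x$ and has a constant kernel $F$. Let $G=\exp(F\oplus\fu')$. The set $\Pi_x^{-1}(0)=h^{-1}(Gx)$ is connected, so it equals $\W_{i+1}(\bar x)$. If $F\ne0$, then $i<l$ and Lemma \ref{compare}(b) gives $e^{\chi_{i+1}}=\rho=e^{\chi_i}$, which is false. Hence $C_x$ is an isomorphism and $G=U'$. This gives \eqref{induction} for $i+1$ if $i<l$, so the above applies to every $i$.

Let $\gamma$ be a $C^1$ curve tangent to $\E_i$ with $\gamma(0)=\bar x$. Write
$$
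h(\gamma(t))=\exp(v(t)+w(t))\,x,\qquad v(t)\in E,\quad w(t)\in\fu' .
$$
Then $v(t)=C_x^{-1}\Pi_x(\gamma(t))=t\,C_x^{-1}\gamma'(0)+o(t)$. Let $n$ be the integer part of $-\log|t|/(\chi_i+\e)$. The curve $f^n\gamma|_{[0,t]}$ has bounded length, so $L^nw(t)$ is bounded. For small $\e$ this gives $w(t)=o(t)$. Thus $(h\circ\gamma)'(0)=C_x^{-1}\gamma'(0)$.

The same reasoning applies to the stable summands. We obtain a H\"older bundle isomorphism $\Theta:TX\to TM$ over $h$ such that $(h\circ\gamma)'=\Theta\gamma'$ for every $C^1$ curve tangent to one of the summands.

It remains to show that $Dh=\Theta$. We work in charts, with a continuous frame $\{\xi_j\}$ adapted to the splitting. Given nearby points $a,b\in X$, write $b-a=\sum t_j\xi_j(a)$. Starting at $a$, follow integral curves of the fields $\xi_j$ in turn for the times $t_j$. The endpoint $a_1$ satisfies, uniformly,
$$
|a_1-b|=o(|b-a|)\quad\text{and}\quad h(a_1)-h(a)=\Theta_a(b-a)+o(|b-a|).
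$$
Repeating the construction from $a_1$ gives points that converge geometrically to $b$. Since $h$ is continuous, summing the increments yields $h(b)-h(a_1)=O(|b-a_1|)$. So $D_ah=\Theta_a$.
\end{proof}

\subsection{Construction of a flag on the homoclinic set of a fixed point}

\begin{proposition}\label{flag}
Let $A$ be a H\"older linear cocycle over $L$ satisfying \eqref{one}.

{\bf (a)} There are H\"older invariant sub-bundles $0=V^0\subsetneq V^1\subsetneq\dots\subsetneq V^k=V$ and H\"older metrics on the quotients $V^j/V^{j-1}$ in which $\rho^{-1}A$ acts by isometries.

{\bf (b)} Suppose also that $A_o$ is diagonalizable and $\tr A^n_p=\tr A_o^n$ whenever $L^np=p$. Then each quotient has a H\"older trivialization in which $A$ is constant.
\end{proposition}

\begin{proof}
We may assume that $\rho=1$. Then all eigenvalues of all return maps have modulus one. By the Liv\v sic theorem \cite{Liv}, we may choose the metric so that $|\det A|=1$, and hence $|\det H|=1$. Let $m=\dim V_o$ and $B=A_o$. For $z$ in the homoclinic set $S=W^s(o)\cap W^u(o)$, put
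$$
g_z=H^s_{z,o}H^u_{o,z}.
$$
Let $\mathcal G$ be the semigroup generated by $B$ and all $g_z$.

\vskip.1cm
{\it Step 1: traces on $\mathcal G$ are bounded.}
Let $w=w_r\cdots w_1$ be a word in the generators. Given $n$, we assign to a letter $g_z$ the orbit segment $z_{-n},\dots,z_{n-1}$, and to a letter $B$ the point $o$ repeated $2n+1$ times. Together these segments form a periodic pseudo-orbit with exponentially small jumps. By the closing lemma \cite[6.4.15]{KtH}, a periodic orbit follows it at an exponentially small distance.

Extend each $A_x$ by zero on $V_x^\perp$, so that it becomes a $\nu\times\nu$ matrix. By (H2),
$$
A^{2n}_{z_{-n}}=H^s_{o,z_n}\,B^ng_zB^n\,H^u_{z_{-n},o}.
$$
By (H3) and \eqref{one}, this differs from $B^ng_zB^n$ by an exponentially small matrix. Now replace the factors along the pseudo-orbit, one at a time, by those along the periodic orbit. All partial products are subexponential by \eqref{one}, so the total error is again exponentially small. Therefore the trace of the return map of the periodic orbit equals $\tau(n)+o(1)$, where
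$$
\tau(n)=\tr\,(w_rB^{2n}\cdots w_1B^{2n}).
$$
In particular, $\limsup|\tau(n)|\le m$.

By the Jordan form of $B$, we have $\tau(n)=\sum_jn^j\tau_j(n)$, where each $\tau_j$ is a linear combination of finitely many sequences $\zeta^n$ with $|\zeta|=1$. Choose return times $n_k\to\infty$ such that $\zeta^{n_k}\to1$ for all these $\zeta$. Then $\tau_j(n+n_k)\to\tau_j(n)$ for every $n$. Since $\tau$ is bounded, it follows from the top degree down that $\tau_j=0$ for $j\ge1$. Hence
$$
|\tr w|=|\tau(0)|=\lim|\tau(n_k)|\le m .
$$

{\it Step 2: the flag at $o$.}
Let $\mathfrak A$ be the real algebra spanned by $\mathcal G$ and $\Id$, and let $\mathfrak R$ be the kernel of the form $\tr(ab)$ on $\mathfrak A$. It is an ideal consisting of nilpotent matrices, so it is nilpotent. By Step 1, the image of $\mathcal G$ in $\mathfrak A/\mathfrak R$ is bounded. So $\mathcal G$ is bounded on each quotient of the flag formed by the subspaces $\mathfrak R^jV_o$. Since $|\det|=1$ on $\mathcal G$, the same holds for the determinant on each quotient. The closure of the image of $\mathcal G$ is then a compact semigroup of invertible maps, and hence a compact group. We choose an invariant inner product on each quotient.

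In case (b), take $w=g_z$ in Step 1. This gives $\tr(g_zB^{2n})-\tr B^{2n}\to0$. Along a sequence with $B^{n_k}\to\Id$ we get $\tr g_z=m$. Since $g_z$ is an isometry on each quotient, it is the identity there. In this case we also choose a basis of each quotient.

\vskip.1cm
{\it Step 3: extension to $M$.}
The flag, the inner products and the bases are preserved by each $g_z$. So $H^s_{o,z}$ and $H^u_{o,z}$ carry them to the same objects at $z\in S$. By (H2), the cocycle has the required form over $S$. If $z,z'\in S$ are close, then $z''=W^s_{loc}(z)\cap W^u_{loc}(z')$ is in $S$. The objects at $z$ are carried to those at $z'$ by
$$
H^u_{z'',z'}H^s_{z,z''}=\Id+O(\dist(z,z')^\alpha).
$$
Comparing with a finite, sufficiently dense subset of $S$, we see that the inner products and the bases are uniformly bounded and uniformly nondegenerate. So all the objects are H\"older on the dense set $S$ and extend to $M$.
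\end{proof}

\subsection{Developing families with values in an isometric bundle}
For the rest of this section $L$ is irreducible with sorted spectrum. By Lemma \ref{sorted}, it is diagonalizable and satisfies (S). We assume \eqref{induction} and keep the notation of Section \ref{reduction}.

We will use the following consequence of \eqref{family} for a developing family $Q$:
\begin{equation}\label{commute}
Q(uwu^{-1}w^{-1})=0\ \text{ and }\ T_uQ(w)=Q(w)\quad\Longrightarrow\quad T_wQ(u)=Q(u).
\end{equation}
Indeed, the first condition gives $Q(uw)=Q(wu)$, that is, $Q(w)+T_wQ(u)=Q(u)+T_uQ(w)$.

\begin{lemma}\label{affine}
Let $Q$ be a developing family on $G$. Suppose that the zero set of every finite linear combination of the sections $Q(u)$, $u\in G$, is $G$-invariant. Then every $Q_x$ is a homomorphism.
\end{lemma}

\begin{proof}
By continuity, it suffices to consider a periodic point $x=L^nx$. Let $Y\subset W_x$ be the span of $Q_x(G)$, and let $g\in G$. By the assumption, each linear relation among the vectors $Q_x(u)$ also holds among the vectors $Q_{gx}(u)$. So there is a linear map $R(g):Y\to Y$ such that
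$$
R(g)\,Q_x(u)=H_{gx,x}Q_{gx}(u)=Q_x(ug)-Q_x(g)\quad\text{for all }u\in G.
$$
This formula shows that $R$ is continuous, $R(e)=\Id$, and $R(g)R(g')=R(g'g)$. Thus $R$ is a smooth anti-homomorphism from $G$ to $GL(Y)$.

Let $B=A^n_x$. By \eqref{family}, $BY=Y$ and $R(L^ng)=BR(g)B^{-1}$. Hence the differential of $R$ at $e$ intertwines $L^n$ with conjugation by $B$. All eigenvalues of $B$ have modulus $\rho^n$, so those of the conjugation have modulus one. But $L^n$ is expanding on the Lie algebra of $G$. Therefore the differential is zero and $R\equiv\Id$.
\end{proof}

\begin{lemma}\label{isometric}
Let $F\ne0$ be an invariant subspace of $E$, and let $G=\exp(F\oplus\fu')$. Let $Q$ be a developing family on $G$ with values in a bundle $W$ on which $\rho^{-1}A$ acts by isometries. Then
$$
Q_x(\exp(v+v'))=q_x(v)\quad\text{for }v\in F,\ v'\in\fu',
$$
where the maps $q_x$ are linear, have a common invariant kernel, and satisfy $T_uq(v)=q(v)$ for all $u\in U$.
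\end{lemma}

\begin{proof}
{\it Step 1: renormalization at return times.}
For $v\in F$, put $q(v)=Q(\exp v)$, and let $\kappa(v)$ be the $L^2$ norm of this section with respect to the Haar measure. The function $\kappa$ is continuous, and the operators $T_u$ are $L^2$ isometries. By \eqref{family},
$$
\kappa(Lv)=\rho\,\kappa(v)\quad\text{and}\quad\kappa((s+t)v)\le\kappa(sv)+\kappa(tv).
$$
Choose $n_k\to\infty$ such that $\rho^{-n_k}L^{n_k}\to\Id$ on $E$, and put $v_k=\rho^{-n_k}L^{n_k}v$. For a fixed $t>0$,
$$
\rho^{n_k}\kappa(v)=\kappa(\rho^{n_k}v_k)\le\frac{\rho^{n_k}}t\,\kappa(tv_k)+O(1).
$$
Dividing by $\rho^{n_k}$ and passing to the limit, we get $t\kappa(v)\le\kappa(tv)$. For $t=2$ this says that
$$
\|q(v)+T_{\exp v}\,q(v)\|_{L^2}\ge2\|q(v)\|_{L^2}.
$$
By the parallelogram law, $T_{\exp v}\,q(v)=q(v)$. This holds at every point, as the sections are continuous. Hence $q(jv)=jq(v)$ for all $j\in\N$ and $v\in F$, and by continuity $q(tv)=tq(v)$ for all $t>0$.

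It follows that $q_{Lx}(\rho^{-1}Lv)=\rho^{-1}A_xq_x(v)$. By Lemma \ref{intertwine}, $T_uq(v)=q(v)$ for all $u\in U$.

\vskip.1cm
{\it Step 2: $Q$ vanishes on $U'$.}
We use downward induction on the moduli $\rho'>\rho$. Suppose that $Q=0$ on $U_{>\rho'}$, which is trivially true for the largest modulus. Let $u\in U_{\ge\rho'}$ and $w\in\exp F$. Their commutator lies in $U_{>\rho'}$. By Step 1 and \eqref{commute}, $T_wQ(u)=Q(u)$.

Let $s$ be a linear combination of such sections $Q(u)$. The holonomies are isometries, so the function $|s|$ is invariant under $\exp F$. By Lemma \ref{invariant}, it is invariant under $U$. Lemma \ref{affine} now shows that each $Q_x$ is a homomorphism on $U_{\ge\rho'}$. By \eqref{vanish}, it is zero there.

\vskip.1cm
{\it Step 3: linearity.}
By Step 2 and \eqref{family}, $Q$ is constant on the cosets of $U'$. Since $G/U'\cong F$, Step 1 gives
$$
q(v+w)=q(v)+T_{\exp v}\,q(w)=q(v)+q(w).
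$$
The statement on the kernel follows from Lemma \ref{intertwine}.
\end{proof}

\subsection{Passing from the quotients to the whole bundle}
Let $\{V^j\}$ be the flag from Proposition \ref{flag}(a). We claim that for $j=k,\dots,1$ there is a {\it nonzero} invariant subspace $F^j\subset E$ such that
\begin{equation}\label{preimage}
P_x^{-1}(V^j_x)=G^j:=\exp(F^j\oplus\fu')\quad\text{for all }x\in M.
\end{equation}
We take $F^k=E$. Suppose that the claim holds for some $j\ge2$. The restriction of $P$ to $G^j$, taken modulo $V^{j-1}$, is a developing family in $V^j/V^{j-1}$. Let $F^{j-1}$ be the kernel given by Lemma \ref{isometric}. Then \eqref{preimage} holds for $j-1$.

To see that $F^{j-1}\ne0$, view $V^{j-1}$ as a sub-bundle of $\E_i$ and take a short regular $C^1$ curve $\gamma$ tangent to it, starting at $\bar x$. By \eqref{derivative}, the curve $\Pi_x\circ\gamma$ stays in $V^{j-1}_x$. So $h\circ\gamma$ lies in $G^{j-1}x$. If $F^{j-1}=0$, then $G^{j-1}=U'$. This is impossible if $U'$ is trivial, and otherwise it contradicts Lemma \ref{compare}(a). The claim is proved.

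Now we apply Lemma \ref{isometric} to the family $P|_{G^1}$, which takes values in $V^1$ itself. It shows that $P=0$ on $U'$, and that $T_uP(w)=P(w)$ for all $u\in U$ and $w\in\exp F^1$. Since $[U,U]\subset U'$, it follows from \eqref{commute} that
$$
T_wP(u)=P(u)\quad\text{for all }u\in U\text{ and }w\in\exp F^1 .
$$
The metrics on the quotients define a volume density $|\det|$ on $V$, which the holonomies preserve. Let $m=\dim V_x$, and let $s_1,\dots,s_m$ be linear combinations of the sections $P(u)$. Then $|\det(s_1,\dots,s_m)|$ is a continuous function invariant under $\exp F^1$. By Lemma \ref{invariant}, it is invariant under $U$.

The set $P_x(U)$ is open, so it spans $V_x$. Hence $s_1(x)=0$ if and only if these determinants vanish at $x$ for all choices of $s_2,\dots,s_m$. Thus the zero set of $s_1$ is $U$-invariant. By Lemma \ref{affine}, every $P_x$ is a homomorphism.

The assumptions of Theorem \ref{main} also hold for $f^{-1}$ and $L^{-1}$, so Proposition \ref{reduce} completes the proof. \qed

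\section{Proofs of Theorems \ref{converse} and \ref{tori}}

\subsection{Shears and the proof of Theorem \ref{converse}}\label{shears}
Let $\fk$ be an invariant rational ideal, let $K=\exp\fk$, and let $\pi:M\to M_K=N/K\Gamma$ be the projection. Suppose that $L$ has an eigenvalue $\la$ on $\fk$ and an eigenvalue $\mu$ on $\fn/\fk$ with
\begin{equation}\label{unsorted}
1<|\la|\le|\mu|.
\end{equation}
Let $F\subset\fk$ be an invariant line or plane, identified with $\R$ or $\C$ so that $L$ acts as multiplication by $\la$. For a $C^\infty$ function $\phi:M_K\to F$ and small $t$, put
$$
f_t(x)=\exp(t\phi(\pi x))\,Lx .
$$
This is an Anosov diffeomorphism covering $L$ on $M_K$. Its derivative preserves $\fk$, equals $\Ad_{\exp t\phi}\circ L$ on $\fk$, and induces $L$ on $\fn/\fk$. The adjoint action is trivial on the spaces $(\fk\cap\fn_j)/(\fk\cap\fn_{j+1})$. So $f_t$ preserves volume, and $D_pf_t^n$ has the characteristic polynomial of $L^n$.

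\begin{lemma}\label{shear}
There is a function $\phi$ such that $f_t$ is not $C^1$ conjugate to $L$ for any small $t\ne0$.
\end{lemma}

\begin{proof}
The continuous function $\psi=\sum_{n\ge0}\la^{-n-1}\phi\circ L^n$ on $M_K$ satisfies $\la\psi-\psi\circ L=\phi$. We first show that $\psi$ is $C^1$ if $f_t$ is $C^1$ conjugate to $L$.

Choose $j$ with $F\subset\fn_j$ and $F\cap\fn_{j+1}=0$, and let $K'=\exp(\fk\cap\fn_{j+1})$. Then $F$ is central modulo $K'$. So the map $h'(x)=\exp(t\psi(\pi x))x$ conjugates the factor of $f_t$ on $N/K'\Gamma$ to $L$. Let $h$ be the conjugacy between $f_t$ and $L$ that is close to the identity. By expansiveness, $h$ covers $h'$. If some conjugacy is $C^1$, then so is $h$ by \cite{W}, and hence so are $h'$ and $\psi$.

Now we choose $\phi$. Take $v\ne0$ in an invariant line or plane of $\fn/\fk$ on which $L$ acts as $\mu$, and put $z_\pm=\exp(\pm v)o\in M_K$. The unstable group acts freely, so the points $L^nz_\pm$ are all distinct. They converge to $o$ as $n\to-\infty$. Fix a large $n_0$. Let $0\le\phi\le1$ be a smooth function with $\phi(z_+)=1$ that vanishes at $o$ and at all other points $L^nz_\pm$ with $n\le n_0$. Then $\psi(o)=0$, and the numbers
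$$
\Delta_n=\psi(L^{-n}z_+)+\psi(L^{-n}z_-),\qquad n\ge0,
$$
satisfy $\Delta_n=\la^{-n}\Delta_0$ and $\Delta_0=\la^{-1}+O(|\la|^{-n_0})\ne0$. If $\psi$ were differentiable at $o$, the linear terms would cancel and give $\Delta_n=o(|\mu|^{-n})$. This contradicts \eqref{unsorted}.
\end{proof}

In the setting of Theorem \ref{converse}, Lemma \ref{sorted} gives \eqref{unsorted} for $L$ or for $L^{-1}$. The maps $f_t$, or their inverses, prove the theorem. \qed

\subsection{Proof of (3)$\Rightarrow$(1) in Theorem \ref{tori}}
Passing to powers of $f$ and $L$, we assume that the minimal polynomial of $L$ is irreducible. Then $L$ is diagonalizable and its eigenspaces are Galois conjugate. An integer vector that annihilates one eigenspace thus annihilates all of them. So for every eigenvalue $\la$,
\begin{equation}\label{galois}
k\in\Z^d\ \text{ and }\ k\cdot\xi=0\text{ for all }\xi\in\ker(L-\la)\subset\C^d\quad\Longrightarrow\quad k=0 .
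\end{equation}
The hypotheses also hold for the inverse maps. By Proposition \ref{reduce}, it suffices to show that \eqref{induction} implies linearity of the maps $P_x$ on $U=\fu$.

The return maps of $A$ are conjugate to powers of $L|_E$, so Proposition \ref{flag}(b) applies. We complexify and diagonalize the constant blocks. This gives a complete H\"older invariant flag in $V\otimes\C$ whose successive quotients are trivial line bundles, on which $A$ acts by eigenvalues of $L|_E$. Let $W$ be the quotient of $V\otimes\C$ by a member of this flag. We prove by induction on $\dim W$ that the projection $Q_x$ of $P_x$ to $W_x$ is linear.

Let $\la$ be the eigenvalue on the first line bundle in $W$, and let $W'$ be the quotient by this line bundle. By induction, the projection of $P_x$ to $W'_x$ is linear. It vanishes on $\fu'$ by \eqref{vanish}, and its complex linear extension maps $E\otimes\C$ onto $W'_x$. Lemma \ref{intertwine} then identifies $W'$ with a fixed quotient of $E\otimes\C$. Choosing a H\"older complement to the line bundle, we obtain coordinates on $W$ in which
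$$
A_x=\begin{pmatrix}\la&a(x)\\0&\Lambda\end{pmatrix},\quad
H_{x+v,x}=\begin{pmatrix}1&b(x,v)\\0&\Id\end{pmatrix},\quad
Q_x(v)=\begin{pmatrix}c(x,v)\\ \ell(v)\end{pmatrix}.
$$
Here $\Lambda=\mathrm{diag}(\mu_j)$, and $\ell=(\ell_j)$ is linear with $\ell_j\circ L=\mu_j\ell_j$.

Suppose that $\mu_j=\la$. The return maps are diagonalizable, so the sums of $a_j$ over periodic orbits vanish. By the Liv\v sic theorem, we can change the complement so that $a_j=0$, and hence $b_j=0$, for all such $j$.

By (H1) and \eqref{family}, for $v,w\in\fu$ we have
\begin{align}
b(x,v+w)&=b(x,v)+b(x+v,w),\label{b}\\
c(x,v+w)&=c(x,v)+c(x+v,w)+b(x,v)\ell(w),\label{c}\\
c(Lx,Lv)&=\la\,c(x,v)+a(x)\ell(v).\label{scale}
\end{align}
Let $\hat b(k,v)$ and $\hat c(k,v)$ be the Fourier coefficients in $x$. We show that each $\hat c(k,\cdot)$ is linear, which implies that $c(x,\cdot)$ is linear.

\vskip.1cm
{\it The case $k\ne0$.}
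Put $e_k(v)=e^{2\pi ik\cdot v}$. By \eqref{galois}, there is $w\in E$ with $e_k(w)\ne1$. The left sides of \eqref{b} and \eqref{c} are symmetric in $v$ and $w$. Equating the two expressions for each of them, we find a number $\gamma_k$ and a row vector $\beta_k$ such that
$$
\hat b(k,v)=\beta_k\,(e_k(v)-1)\quad\text{and}\quad
\hat c(k,v)=\gamma_k\,(e_k(v)-1)-\beta_k\,\ell(v).
$$
The $j$th entry of $\beta_k$ is zero if $\mu_j=\la$. Comparing the nonlinear terms in \eqref{scale} gives $\gamma_k=\la\gamma_{L^\top k}$. So $\gamma_{k_n}=\la^n\gamma_k$ for $k_n=(L^\top)^{-n}k$. For $v\in E$ we have $|L^{-n}v|=\rho^{-n}|v|$, and hence
$$
\hat c(k_n,v)=2\pi i\,\gamma_k\,\la^n\,k\cdot L^{-n}v-\beta_{k_n}\ell(v)+O(\rho^{-n}).
$$
The left side tends to zero by the Riemann--Lebesgue lemma. The main term on the right is linear in $v$, so it tends to zero on all of $E\otimes\C$. We evaluate it at $\xi\in\ker(L-\la)$. Since $\ell_j(\xi)=0$ when $\mu_j\ne\la$, we have $\beta_{k_n}\ell(\xi)=0$. So the value is $2\pi i\,\gamma_k\,k\cdot\xi$ for every $n$. By \eqref{galois}, $\gamma_k=0$.

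\vskip.1cm
{\it The case $k=0$.}
By \eqref{b} and \eqref{c}, the function
$$
\sigma(v,w)=\hat c(0,v+w)-\hat c(0,v)-\hat c(0,w)=\hat b(0,v)\ell(w)
$$
is bilinear. By \eqref{scale}, $\sigma(v,w)=\la^n\sigma(L^{-n}v,L^{-n}w)=O(\rho^{-n})$. So $\sigma=0$.

\vskip.1cm
This completes the induction and proves (1). Under condition (3), all rational factors of the characteristic polynomial of the original $L$ have the same set of moduli of roots. For such $L$, the existence of a $C^1$ conjugacy to a $C^\infty$ diffeomorphism of $\T^d$ implies that every conjugacy is $C^\infty$ \cite[Theorem 1.1]{KSW}. This gives the last statement of the theorem.

\subsection{Proof of (2)$\Rightarrow$(3) in Theorem \ref{tori}}
Clearly (1) implies (2). Suppose that (3) fails. We choose $\fk$ and $F$ in Section \ref{shears} so that $f_t$ has the periodic data of $L$ for all small $t$. Then Lemma \ref{shear} shows that (2) fails.

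\vskip.1cm
{\it Case 1: $L$ is diagonalizable.}
Choose $q$ so that, for eigenvalues $\la$ and $\mu$, the equality $\la^n=\mu^n$ for some $n\ge1$ implies $\la^q=\mu^q$. The minimal polynomial of $L^q$ is square-free and reducible. So there is a nontrivial rational invariant splitting $\R^d=\fk\oplus\fk'$ such that no power of $L$ has a common eigenvalue on $\fk$ and $\fk'$. Exchanging the summands if necessary, we have \eqref{unsorted}. The matrix $D_pf_t^n$ is block triangular, with diagonal blocks $L^n|_{\fk}$ and $L^n|_{\fk'}$. These have disjoint spectra, so the matrix is conjugate to $L^n$.

\vskip.1cm
{\it Case 2: $L$ is not diagonalizable.}
Write $L=L_s\exp Z$, where $L_s$ is semisimple, $Z\ne0$ is nilpotent, and the two are rational and commute. Let $m\ge1$ be maximal with $Z^m\ne0$. Put $\fk=\ker Z^m$ and $J=\operatorname{im}Z^m\subset\fk$. The map $Z^m$ identifies $\R^d/\fk$ with $J$. So we can take $F\subset J$ and $\mu=\la$.

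Let $\fz$ be the space of matrices that vanish on $\fk$ and take values in $J$. It is normalized by $L_s$, and $\eta\eta'=Z\eta=\eta Z=0$ for $\eta,\eta'\in\fz$. We have $D_xf_t=L(\Id+t\eta_x)$ with bounded $\eta_x\in\fz$. Hence
$$
D_pf_t^n=L^n\Big(\Id+t\sum_{j=0}^{n-1}L_s^{-j}\,\eta_{f_t^jp}\,L_s^j\Big).
$$
Write $\fz=\fz_0\oplus\fz_1$, where $\fz_0$ and $\fz_1$ are the kernel and the image of the map $\zeta\mapsto L_s^{-n}\zeta L_s^n-\zeta$. Conjugating by $\Id+\zeta$ with a suitable $\zeta\in\fz$ removes the $\fz_1$ component of the sum. So $D_pf_t^n$ is conjugate to
$$
L^n(\Id+n\eta)=L_s^n\exp(n(Z+\eta))\quad\text{with }\eta\in\fz_0 .
$$
Conjugation by $L_s$ is semisimple, and its eigenvalues on $\fz_0$ are roots of unity. Therefore $\|\eta\|\le C|t|$, with $C$ independent of $n$ and $p$.

Let $Y\subset\C^d$ be an eigenspace of $L_s^n$. It is invariant under $Z$ and $\eta$, and only finitely many such spaces occur as $n$ varies. We have $\eta Y\subset Z^mY$, so $(Z+\eta)Y\subset ZY$. For small $t$, it follows that $Z+\eta$ and $Z$ have the same rank on $Y$. Also, $(Z+\eta)^j=Z^j$ for $j\ge2$. So these two maps have the same Jordan form on each $Y$, and $D_pf_t^n$ is conjugate to $L^n$. This completes the proof of Theorem \ref{tori}. \qed

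\end{document}
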